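\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vor}{\mathrm{Vor}}
\newcommand{\En}{\mathcal E}
\newcommand{\G}{\mathcal G}

\title{Gaussian couplings, Euclidean sections and sets avoiding a distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

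\begin{abstract}
We bound the density of measurable sets avoiding distance one in a
finite-dimensional normed space. If the space has a $k$-dimensional
subspace within a factor two of Euclidean, then every such set has upper
density at most $e^{-ck}$, where $c>0$ is an absolute constant.

The extremal density is therefore exponentially small in the dimension,
and the measurable chromatic number exponentially large, for all spaces
of bounded volume ratio and all spaces of bounded cotype~$2$ constant.
This order of decay is optimal. In particular, the Bachoc--Robins
conjecture holds up to the base of the exponential for the Voronoi cells
of all lattices outside a set of exponentially small measure.

The proof uses neither finite unit-distance graphs nor Fourier decay of
the unit sphere. We steer two Brownian particles into the set while
holding their distance fixed, and estimate the cost of this constraint by
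relative entropy. Whether the decay is exponential for every norm is not
decided here.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the density version of the Hadwiger--Nelson problem
in normed spaces of large dimension. We begin with the problem and the
earlier work on it, and then state our results and describe the method.

\subsection{Sets avoiding a distance}

Let $V=(\R^n,\|\cdot\|)$ be a normed space. A subset $A\subseteq V$
\emph{avoids distance one} if $\|x-y\|\neq1$ for all $x,y\in A$. For $A$
Lebesgue measurable, its \emph{upper density} is
\[
\overline d(A):=\limsup_{R\to\infty}\frac{\vol(A\cap[-R,R]^n)}{(2R)^n}.
\]
We denote by $m_1(V)$ the supremum of the upper densities of the
measurable sets avoiding distance one. The \emph{measurable chromatic
number} $\chi_m(V)$ is the least number of such sets needed to cover $V$.
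Since upper density is subadditive, $\chi_m(V)\geq1/m_1(V)$.

For every norm we have
\begin{equation}\label{eq:trivial}
4^{-n}\leq m_1(V)\leq\frac12.
\end{equation}
The upper bound holds because $A$ is disjoint from its translate by a
unit vector. For the lower bound, take a maximal set of points at mutual
distances at least $2$. The balls of radius $2$ around them cover the
space, and the union of the open balls of radius $1/2$ around them avoids
distance one. This leads to the following question.

\begin{question}\label{ques:main}
For which normed spaces $V$ is $m_1(V)$ exponentially small in $\dim V$?
\end{question}

For the Euclidean norm, exponential decay was proved by Frankl and
Wilson~\cite{FW}. The base was later improved, notably by
Raigorodskii~\cite{Rai} and by Bachoc, Passuello and Thiery~\cite{BPT}.
The argument of Frankl and Wilson rests on a graph whose vertices are
$0/1$-vectors, and so it applies equally to the $\ell_p$-norms.

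Another source of examples comes from tilings. If the unit ball of $V$
tiles the space by translations along a lattice, then shrinking each open
tile by a factor two gives $m_1(V)\geq2^{-n}$. Bachoc and Robins
conjectured that equality holds. Bachoc, Bellitto, Moustrou and
P\^echer~\cite{BBMP}, where the conjecture is stated, proved it in the
plane and for the Voronoi cells of the root lattices $A_n$, and obtained
a bound of order $2^{-n}$ for those of the lattices $D_n$.

These arguments depend on the exact shape of the unit sphere. They use
either a discrete configuration with very many unit distances, or the
harmonic analysis of the round sphere. An arbitrarily small perturbation
of the norm can destroy both. Indeed, Alon, Buci\'c and
Sauermann~\cite{ABS} showed that for a typical norm on $\R^n$, in the
sense of Baire category, $N$ points span at most $\frac n2N\log_2N$ unit
distances. To our knowledge, exponential decay was not known even for all
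the norms within a fixed factor $1+\varepsilon$ of the Euclidean one.

\subsection{Euclidean sections}

Denote by $k(V)$ the largest dimension of a subspace $E\subseteq V$ that
carries a Euclidean norm $|\cdot|$ with
\[
|x|\leq\|x\|\leq2|x|\qquad\text{for each }x\in E.
\]
Our main result is the following.

\begin{thm}\label{thm:main}
For every nonzero finite-dimensional real normed space $V$,
\[
m_1(V)\leq\exp\bigl(-2^{-26}k(V)\bigr)
\quad\text{and}\quad
\chi_m(V)\geq\exp\bigl(2^{-26}k(V)\bigr).
\]
\end{thm}

We have not tried to optimize the constant. Since $k(V)$ is proportional
to $\dim V$ for large classes of spaces, the theorem answers
Question~\ref{ques:main} for these classes. Recall that the \emph{volume
ratio} of an $n$-dimensional space with unit ball $K$ is the minimum of
$(\vol K/\vol D)^{1/n}$ over the centered ellipsoids $D\subseteq K$.

\begin{cor}\label{cor:classes}
There is an absolute constant $c>0$ such that the following statements
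hold for each normed space $V$ of dimension $n$.
\begin{enumerate}
\item If $V$ has volume ratio $v$, then $m_1(V)\leq\exp(-cn/v^2)$.
\item If $V$ has cotype $2$ constant $C$, then
$m_1(V)\leq\exp(-cn/C^2)$.
\item If $V$ is a subspace of $L_p$ or of the Schatten class $S_p$, with
$1\leq p\leq2$, then $m_1(V)\leq e^{-cn}$.
\end{enumerate}
\end{cor}

By~\eqref{eq:trivial}, the linear dependence of the exponent on $n$ is
best possible.

For a lattice $\Lambda\subset\R^n$ of full rank, let $V_\Lambda$ be the
normed space whose unit ball is the Voronoi cell $\Vor(\Lambda)$ of the
origin. Let $\Delta(\Lambda)$ be the density of the sphere packing
defined by $\Lambda$.

\begin{cor}\label{cor:voronoi}
There is an absolute constant $c>0$ such that
\[
2^{-n}\leq m_1(V_\Lambda)\leq\exp\bigl(-cn\,\Delta(\Lambda)^{2/n}\bigr)
\]
for each lattice $\Lambda\subset\R^n$. For $n\geq2$, a Haar random
lattice of covolume one satisfies $m_1(V_\Lambda)\leq e^{-cn/16}$ with
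probability at least $1-2^{-n}$.
\end{cor}

Our results stop short of a complete answer in two ways. First, $k(V)$
can be of order $\log n$, as it is for the cube, so
Theorem~\ref{thm:main} does not give exponential decay for all norms.
Second, Corollary~\ref{cor:voronoi} does not give the exact value
conjectured by Bachoc and Robins.

\subsection{The coupling}

Theorem~\ref{thm:main} is deduced from a statement in which neither
convexity nor symmetry plays a role. We call a function
$N\colon\R^m\to\R$ a \emph{round gauge} if, for all $x,y\in\R^m$ and
$t\geq0$,
\[
N(tx)=tN(x),\qquad N(x)\geq|x|,\qquad |N(x)-N(y)|\leq2|x-y|.
\]
A subset of $\R^m$ is called \emph{periodic} if it is invariant under
$L\Z^m$ for some $L>0$.

\begin{thm}\label{thm:gauge}
Let $m\geq2^{25}$ and let $N$ be a round gauge on $\R^m$. Let
$B\subseteq\R^m$ be a closed periodic set of density at least
$\exp(-2^{-25}m)$. Then for each $\rho>0$ there are $x,y\in B$ with
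$N(x-y)=\rho$.
\end{thm}

It is easy to find points of $B$ whose distance is approximately $\rho$.
The difficulty is to reach $\rho$ exactly, since $B$ may oscillate at
arbitrarily many small scales. We treat all the scales at once, as
follows.

\begin{itemize}
\item We choose a random pair of points at distance exactly $\rho$ at
both of which a Gaussian average of the indicator function of $B$ is not
too small; see Proposition~\ref{prop:start}.
\item We move both points by the same Brownian motion, and give each the
drift that conditions a Brownian motion to end in $B$. We add to the
first point a radial correction which keeps the distance constant; see
Proposition~\ref{prop:ito}.
\item The correction does harm only when the drift is aligned with the
segment joining the two points. Under a reference measure, the initial
direction of this segment is uniform and independent of the drift, so
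alignment is exponentially unlikely in $m$. Our coupling has too little
relative entropy to produce it; see Proposition~\ref{prop:align}.
\end{itemize}

The drift in the second step is that of F\"ollmer~\cite{Fol}. Its use in
proving Gaussian inequalities was developed by Lehec~\cite{Leh}, and the
idea of perturbing it and measuring the perturbation with Girsanov's
theorem appears in the work of Eldan and Lee~\cite{EL}. What we add is
the constrained coupling of two such processes and the estimate on
alignment.

\subsection{Organization}
Section~\ref{sec:prelim} collects the Gaussian estimates that we need and
reduces the problem to periodic sets and smooth gauges. The initial pair
is chosen in Section~\ref{sec:start}, the coupling is constructed in
Section~\ref{sec:motion}, and the proof of Theorem~\ref{thm:gauge} is
completed in Section~\ref{sec:entropy}. Section~\ref{sec:norms} contains
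the proofs of Theorem~\ref{thm:main} and its corollaries.

\section{Preliminaries}\label{sec:prelim}

Throughout, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ are the standard
Euclidean norm and scalar product on $\R^m$, and $G$ is a standard
Gaussian vector in $\R^m$. Thus $\omega:=G/|G|$ is uniformly distributed
on the unit sphere. Logarithms are natural.

\subsection{Gaussian estimates}

We use the Gaussian concentration inequality in the following form; see
\cite[Thm.~5.6]{BLM}. If $N\colon\R^m\to\R$ is $2$-Lipschitz, then
\begin{equation}\label{eq:conc}
\Pr\bigl(|N(G)-\E N(G)|>h\bigr)\leq2e^{-h^2/8}
\qquad\text{for each }h>0.
\end{equation}
The next three lemmas are standard, and we include their short proofs.

\begin{lemma}\label{lem:harnack}
Let $B\subseteq\R^m$ be measurable and put $f(x):=\Pr(x+G\in B)$. Then
\[
f(x+w)\geq e^{-|w|^2}f(x)^2\qquad\text{for all }x,w\in\R^m.
\]
\end{lemma}

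\begin{proof}
A change of variables and the Cauchy--Schwarz inequality give
\[
f(x)=\E\Bigl[\mathbf 1_B(x+w+G)\,e^{-\langle w,G\rangle-|w|^2/2}\Bigr]
\leq f(x+w)^{1/2}\,e^{|w|^2/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sphere}
Let $\Sigma$ be a positive semidefinite symmetric $m\times m$ matrix of
trace at most $1$. Then
\[
\E\exp\Bigl(\frac m4\langle\Sigma\omega,\omega\rangle\Bigr)\leq\sqrt2.
\]
\end{lemma}

\begin{proof}
The left-hand side is convex in $\Sigma$, and $\Sigma$ is a convex
combination of $0$ and of orthogonal projections of rank one. By
rotation invariance, it suffices to bound $\E\exp(m\omega_1^2/4)$. For
each $j\geq1$,
\[
\E(m\omega_1^2)^j=\frac{m^j}{m(m+2)\cdots(m+2j-2)}\,\E G_1^{2j}
\leq\E G_1^{2j}.
\]
Summing the exponential series, we get
$\E\exp(m\omega_1^2/4)\leq\E\exp(G_1^2/4)=\sqrt2$.
\end{proof}

For probability measures $\PP\ll\QQ$, write
$D(\PP\|\QQ):=\E_\PP\log(d\PP/d\QQ)$ for the relative entropy.

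\begin{lemma}\label{lem:entropy}
For each bounded random variable $\varphi$,
\[
\E_\PP\varphi\leq D(\PP\|\QQ)+\log\E_\QQ e^\varphi.
\]
\end{lemma}

\begin{proof}
Put $\psi:=d\PP/d\QQ$. By Jensen's inequality,
$\E_\PP\log(e^\varphi/\psi)\leq\log\E_\PP(e^\varphi/\psi)
\leq\log\E_\QQ e^\varphi$.
\end{proof}

\subsection{Two reductions}

The first lemma lets us pass to a subspace and to a closed periodic set.

\begin{lemma}\label{lem:periodic}
Let $V=(\R^n,\|\cdot\|)$ be a normed space. Let $E\subseteq V$ be a
subspace, identified linearly with $\R^m$ in such a way that
$|x|\leq\|x\|$ on $E$. If $m_1(V)>\delta>0$, then there is a closed
periodic subset of $E$ of density greater than $\delta$ which avoids
distance one.
\end{lemma}

\begin{proof}
Choose a measurable set $A\subseteq V$ avoiding distance one and a number
$\delta'$ with $\overline d(A)>\delta'>\delta$. Choose $L>2$ so large
that $1-(1-2/L)^m<\delta'-\delta$. For $x\in V$, put
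\[
A_x:=\{y\in[0,L]^m\subset E\mid x+y\in A\}.
\]
By Fubini's theorem, $A_x$ is measurable for almost every $x$, and the
average of $L^{-m}\vol_m(A_x)$ over $x\in[-R,R]^n$ differs from the
density of $A$ in this cube by a quantity tending to $0$ as
$R\to\infty$. Hence $\vol_m(A_x)>\delta'L^m$ for some $x$.

It follows that $A_x\cap[0,L-2]^m$ contains a compact set $C$ of volume
greater than $\delta L^m$. The set $C$ avoids distance one, and points in
distinct translates of $C$ by $L\Z^m$ are at distance at least $2$. Thus
$C+L\Z^m$ has the required properties.
\end{proof}

We say that a round gauge is \emph{smooth} if it is of class $C^\infty$
away from the origin.

\begin{lemma}\label{lem:smooth}
It is enough to prove Theorem~\ref{thm:gauge} when $N$ is smooth and
$\rho=\E N(G)$.
\end{lemma}

\begin{proof}
Dilating $B$ preserves the hypotheses, so for a given $N$ all the values
of $\rho$ are equivalent.

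Let $N$ be any round gauge. Let $\phi_j$ be smooth probability densities
on $\mathrm{SO}(m)$ whose supports shrink to the identity, and set
\[
N_j(x):=\int_{\mathrm{SO}(m)}N(Ux)\,\phi_j(U)\,dU.
\]
Each $N_j$ is a round gauge, and $N_j\to N$ uniformly on bounded sets.
For a fixed unit vector $x_0$, the value
$N_j(U_0x_0)=\int N(Ux_0)\phi_j(UU_0^{-1})\,dU$ depends smoothly on
$U_0\in\mathrm{SO}(m)$. So $N_j$ is smooth.

Suppose that $x_j,y_j\in B$ satisfy $N_j(x_j-y_j)=\rho$. Then
$|x_j-y_j|\leq\rho$, and by periodicity we may assume that the $x_j$ are
bounded. Since $B$ is closed, a subsequence converges to a pair
$x,y\in B$ with $N(x-y)=\rho$.
\end{proof}

\section{The coupling I: Initial pair}\label{sec:start}

From here to the end of Section~\ref{sec:entropy}, we fix $m\geq2^{25}$,
a smooth round gauge $N$ on $\R^m$, and a closed set $B$, invariant under
$L\Z^m$, of density at least $e^{-b}$. Here and below,
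\begin{equation}\label{eq:constants}
b:=2^{-25}m\geq1,\qquad \kappa:=64b=2^{-19}m,\qquad r:=\E N(G).
\end{equation}
Since $N(G)\geq|G|\geq m^{-1/2}\sum_i|G_i|$, we have
\begin{equation}\label{eq:r}
r^2\geq\frac{2m}\pi\geq\frac m2.
\end{equation}

Put $f(x):=\Pr(x+G\in B)$. Let $X_0$ be uniformly distributed on
$[0,L]^m$ and independent of $G$, and define
\[
Z_0:=\frac{r}{N(G)}\,G,\qquad Y_0:=X_0-Z_0.
\]
Thus $N(X_0-Y_0)=r$. The purpose of this section is to prove the
following estimate.

\begin{prop}\label{prop:start}
The event
\[
\G:=\bigl\{f(X_0)\geq e^{-\kappa}\text{ and }f(Y_0)\geq e^{-\kappa}\bigr\}
\]
has probability at least $e^{-\kappa}$.
\end{prop}

\begin{proof}
The function $f$ is periodic, takes values in $[0,1]$, and has mean at
least $e^{-b}$. Expanding it in a Fourier series, we find
\[
\E\bigl[f(X_0)f(X_0-G)\bigr]
=\sum_{\xi\in(2\pi/L)\Z^m}|\widehat f(\xi)|^2e^{-|\xi|^2/2}
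\geq|\widehat f(0)|^2\geq e^{-2b}.
\]
Therefore the event
\[
\G_1:=\bigl\{f(X_0)f(X_0-G)\geq\tfrac12e^{-2b}\bigr\}
\]
has probability at least $\frac12e^{-2b}$. By~\eqref{eq:conc}, the event
\[
\G_2:=\bigl\{|N(G)-r|^2\leq40b\bigr\}
\]
fails with probability at most $2e^{-5b}\leq\frac14e^{-2b}$. So
$\G_1\cap\G_2$ has probability at least $\frac14e^{-2b}\geq e^{-\kappa}$.

It remains to check that $\G_1\cap\G_2\subseteq\G$. On $\G_1$, both
$f(X_0)$ and $f(X_0-G)$ are at least $\frac12e^{-2b}\geq e^{-\kappa}$. On
$\G_2$,
\[
|Z_0-G|=\frac{|G|}{N(G)}\,|r-N(G)|\leq\sqrt{40b}.
\]
On the intersection, Lemma~\ref{lem:harnack} thus yields
\[
f(Y_0)\geq e^{-40b}f(X_0-G)^2\geq\tfrac14e^{-44b}\geq e^{-\kappa}.
\qedhere
\]
\end{proof}

\section{The coupling II: Motion at constant distance}\label{sec:motion}

In this section we extend $(X_0,Y_0)$ to a process $(X_t,Y_t)$ with
$N(X_t-Y_t)=r$. We first construct the paths under a reference measure
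$\QQ$, and then introduce the drifts by a change of measure.

\subsection{The drift}

Fix $T\in(0,1)$. For $t\in[0,T]$ and $x\in\R^m$, set
\[
F(t,x):=\Pr\bigl(x+\sqrt{1-t}\,G\in B\bigr),
\qquad u(t,x):=\nabla_x\log F(t,x).
\]
Then $F(0,\cdot)=f$. The function $F$ is smooth and periodic in $x$, and
$0<F\leq1$ because $B$ has positive measure. In particular, $u$ and its
derivatives are bounded on $[0,T]\times\R^m$. These bounds depend on $T$,
and they will be used only to justify the stochastic calculus. The heat
equation $\partial_tF+\frac12\Delta F=0$ gives
\begin{equation}\label{eq:heat}
\partial_t\log F+\frac12\Delta\log F=-\frac12|u|^2.
\end{equation}

\subsection{The paths}

Under $\QQ$, let $X_0$ and $G$ be as in Section~\ref{sec:start}, and let
$(\beta_t)_{0\leq t\leq T}$ be a standard Brownian motion in $\R^m$
independent of both. We use the filtration generated by $X_0$, $G$ and
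$\beta$, in which $X_0$ and $G$ are known at time $0$. Put
\[
X_t:=X_0+\beta_t.
\]
Under $\QQ$, the whole path $X$ is independent of $G$.

Let $S:=\{z\in\R^m\mid N(z)=r\}$. Euler's identity gives
$\langle\nabla N(z),z\rangle=r$ on $S$. Hence $S$ is a compact smooth
hypersurface, and for each $z\in S$ and $w\in\R^m$, the vector
\[
\pi_z(w):=w-\langle\nabla N(z),w\rangle\,\frac zr
\]
is tangent to $S$ at $z$. For each path $X$, define $Z_t$ as the solution
of the ordinary differential equation
\begin{equation}\label{eq:ode}
\dot Z_t=\pi_{Z_t}\bigl(u(t,X_t)-u(t,X_t-Z_t)\bigr)
\end{equation}
starting at $Z_0\in S$. The right-hand side is a vector field on the
compact manifold $S$, continuous in $t$ and uniformly Lipschitz in $Z_t$.
So the solution exists on $[0,T]$, is unique, and is adapted. Put
$Y_t:=X_t-Z_t$. For every outcome,
\begin{equation}\label{eq:distance}
N(X_t-Y_t)=r\qquad\text{for all }t\in[0,T].
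\end{equation}

We will use the following notation:
\begin{align*}
p_t&:=u(t,X_t),& q_t&:=u(t,Y_t),&
\theta_t&:=Z_t/r,\\
\ell_t&:=\langle\nabla N(Z_t),p_t-q_t\rangle,&
a_t&:=p_t-\ell_t\theta_t,&
e_t&:=|p_t|^2+|q_t|^2.
\end{align*}
Equation~\eqref{eq:ode} then reads $\dot Z_t=a_t-q_t$. Since
$|\nabla N|\leq2$ and $|\theta_t|\leq1$, we have
$|\ell_t|\leq2|p_t-q_t|$, and hence $|a_t|\leq3|p_t|+2|q_t|$ and
$|\dot Z_t|\leq3|p_t-q_t|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bounds}
\ell_t^2\leq8e_t,\qquad|a_t|^2\leq13e_t,\qquad|\dot Z_t|^2\leq18e_t.
\end{equation}

Finally, define the \emph{energy} $\En_t:=\int_0^te_s\,ds$. Let $\tau$ be
the first time at which $\En_t=8\kappa$, with $\tau:=T$ if there is no
such time. Thus $\En_\tau\leq8\kappa$, and $\tau=T$ whenever this
inequality is strict.

\subsection{The change of measure}

Define $\PP$ by
\[
\frac{d\PP}{d\QQ}:=\frac{\mathbf 1_\G}{\QQ(\G)}
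\exp\Bigl(\int_0^\tau\langle a_t,d\beta_t\rangle
-\frac12\int_0^\tau|a_t|^2\,dt\Bigr).
\]
The event $\G$ is determined at time $0$, and the process $a$ is bounded
and adapted. By Girsanov's theorem \cite[Section~3.5]{KS}, $\PP$ is a
probability measure under which
\[
W_t:=\beta_t-\int_0^{t\wedge\tau}a_s\,ds
\]
is a Brownian motion. Up to time $\tau$, we have
\begin{equation}\label{eq:sde}
dX_t=(p_t-\ell_t\theta_t)\,dt+dW_t
\quad\text{and}\quad
dY_t=q_t\,dt+dW_t.
\end{equation}

\begin{prop}\label{prop:relent}
We have $D(\PP\|\QQ)\leq53\kappa$.
\end{prop}

\begin{proof}
Substitute $d\beta_t=dW_t+a_t\,dt$ in the logarithm of the density. The
stochastic integral with respect to $W$ has mean zero under $\PP$, so
\[
D(\PP\|\QQ)=\log\frac1{\QQ(\G)}+\frac12\,\E_\PP\int_0^\tau|a_t|^2\,dt.
\]
By Proposition~\ref{prop:start} and~\eqref{eq:bounds}, this is at most
$\kappa+\frac12\cdot13\cdot8\kappa=53\kappa$.
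\end{proof}

The next proposition isolates the effect of the radial correction. Set
\[
H_t:=-\log F(t,X_t)-\log F(t,Y_t),
\]
and note that both summands are nonnegative.

\begin{prop}\label{prop:ito}
We have
\[
\E_\PP\Bigl[H_\tau+\frac12\En_\tau\Bigr]
\leq2\kappa+\Bigl(64\kappa\;\E_\PP\int_0^\tau
\langle p_t,\theta_t\rangle^2\,dt\Bigr)^{1/2}.
\]
\end{prop}

\begin{proof}
By It\^o's formula, \eqref{eq:heat} and~\eqref{eq:sde}, up to time
$\tau$,
\begin{align*}
d\log F(t,X_t)&=\Bigl(\frac12|p_t|^2
-\ell_t\langle p_t,\theta_t\rangle\Bigr)dt+\langle p_t,dW_t\rangle,\\
d\log F(t,Y_t)&=\frac12|q_t|^2\,dt+\langle q_t,dW_t\rangle.
\end{align*}
The processes $p$ and $q$ are bounded, so the stochastic integrals
stopped at $\tau$ have mean zero. Adding the two identities, we obtain
\[
\E_\PP\Bigl[H_\tau+\frac12\En_\tau\Bigr]
=\E_\PP H_0+\E_\PP\int_0^\tau\ell_t\langle p_t,\theta_t\rangle\,dt.
\]
Since $\PP(\G)=1$, the first term on the right is at most $2\kappa$.
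To bound the second, use the Cauchy--Schwarz inequality together with
$\int_0^\tau\ell_t^2\,dt\leq8\En_\tau\leq64\kappa$.
\end{proof}

\section{The coupling III: Alignment}\label{sec:entropy}

We now show that only a small part of the energy lies in the direction
$\theta_t$, and deduce Theorem~\ref{thm:gauge}. This is the place where
the dimension is used.

\subsection{The alignment estimate}

\begin{prop}\label{prop:align}
We have
\[
\E_\PP\int_0^\tau\langle p_t,\theta_t\rangle^2\,dt
\leq2^{13}\,\frac{\kappa^2}m.
\]
\end{prop}

The proof rests on two claims. The first says that $\theta_t$ moves
little.

\begin{claim}\label{claim:move}
For each $t\leq\tau$, we have $|\theta_t-\theta_0|^2\leq288\kappa/m$.
\end{claim}

\begin{proof}
Since $t\leq1$, the Cauchy--Schwarz inequality, \eqref{eq:r}
and~\eqref{eq:bounds} give
\[
|\theta_t-\theta_0|^2\leq\frac1{r^2}\int_0^t|\dot Z_s|^2\,ds
\leq\frac2m\cdot18\cdot8\kappa.\qedhere
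\]
\end{proof}

The second concerns the initial direction $\omega=G/|G|$.

\begin{claim}\label{claim:initial}
We have
\[
\E_\PP\int_0^\tau\langle p_t,\omega\rangle^2\,dt\leq1728\,\frac{\kappa^2}m.
\]
\end{claim}

\begin{proof}
The stopping time $\tau$ depends on $\omega$, so we replace it by one
that does not. Let $\sigma$ be the first time at which
$\int_0^t|p_s|^2\,ds=8\kappa$, with $\sigma:=T$ if there is no such time.
Then $\tau\leq\sigma$. Consider the random matrix
\[
\Sigma:=\frac1{8\kappa}\int_0^\sigma p_tp_t^{\mathsf T}\,dt.
\]
It is positive semidefinite and has trace at most $1$. As
$p_t=u(t,X_t)$, it is a function of the path $X$ alone. Under $\QQ$, it
is therefore independent of $\omega$, and Lemma~\ref{lem:sphere} gives
\[
\E_\QQ\exp\Bigl(\frac m4\langle\Sigma\omega,\omega\rangle\Bigr)\leq\sqrt2.
\]
By Lemma~\ref{lem:entropy} and Proposition~\ref{prop:relent},
\[
\frac m4\,\E_\PP\langle\Sigma\omega,\omega\rangle
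\leq53\kappa+\log\sqrt2\leq54\kappa.
\]
Consequently,
\[
\E_\PP\int_0^\tau\langle p_t,\omega\rangle^2\,dt
\leq8\kappa\,\E_\PP\langle\Sigma\omega,\omega\rangle
\leq8\kappa\cdot\frac{216\kappa}m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:align}]
We have $\theta_0=\omega/N(\omega)$ with $N(\omega)\geq1$. Hence
\[
\langle p_t,\theta_t\rangle^2
\leq2\langle p_t,\omega\rangle^2+2|p_t|^2|\theta_t-\theta_0|^2.
\]
Integrate up to $\tau$ and take expectations. By the two claims and the
bound $\int_0^\tau|p_t|^2\,dt\leq8\kappa$, the result is at most
\[
(2\cdot1728+2\cdot8\cdot288)\,\frac{\kappa^2}m
=8064\,\frac{\kappa^2}m\leq2^{13}\,\frac{\kappa^2}m.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gauge}}

By Lemma~\ref{lem:smooth}, it suffices to find $x,y\in B$ with
$N(x-y)=r$ in the setting of Section~\ref{sec:start}.

Let $T\in(0,1)$. Propositions~\ref{prop:ito} and~\ref{prop:align},
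together with~\eqref{eq:constants}, yield
\[
\E_\PP\Bigl[H_\tau+\frac12\En_\tau\Bigr]
\leq2\kappa+\kappa\Bigl(\frac{2^{19}\kappa}m\Bigr)^{1/2}=3\kappa.
\]
So there is an outcome for which $H_\tau+\frac12\En_\tau\leq3\kappa$. For
this outcome $\En_\tau\leq6\kappa<8\kappa$, whence $\tau=T$ and
$H_T\leq3\kappa$. In view of~\eqref{eq:distance}, we have found points
$x_T,y_T\in\R^m$ such that
\begin{equation}\label{eq:final}
N(x_T-y_T)=r,\qquad F(T,x_T)\geq e^{-3\kappa},\qquad
F(T,y_T)\geq e^{-3\kappa}.
\end{equation}
The number $\kappa$ does not depend on $T$.

For each $x\notin B$, Markov's inequality gives
\[
F(T,x)\leq\Pr\bigl(\sqrt{1-T}\,|G|\geq\dist(x,B)\bigr)
\leq\frac{m(1-T)}{\dist(x,B)^2}.
\]
It follows from~\eqref{eq:final} that $\dist(x_T,B)$ and $\dist(y_T,B)$
tend to $0$ as $T\to1$. After translating both points by an element of
$L\Z^m$, we may assume that $x_T\in[0,L]^m$. Moreover,
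$|x_T-y_T|\leq r$. Along a sequence of values of $T$ tending to $1$, the
pairs $(x_T,y_T)$ thus converge to a pair $(x,y)$ with $N(x-y)=r$. Since
$B$ is closed, both $x$ and $y$ belong to $B$. \qed

\section{Normed spaces and Voronoi cells}\label{sec:norms}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $m:=k(V)$. If $m<2^{25}$, then~\eqref{eq:trivial} gives
\[
m_1(V)\leq\frac12<e^{-1/2}<\exp(-2^{-26}m).
\]

Suppose that $m\geq2^{25}$. Choose a subspace $E\simeq\R^m$ of $V$ on
which $|x|\leq\|x\|\leq2|x|$. By the triangle inequality, the restriction
of $\|\cdot\|$ to $E$ is a round gauge. If we had
$m_1(V)>\exp(-2^{-25}m)$, then Lemma~\ref{lem:periodic} would give a
closed periodic subset of $E$ of density greater than $\exp(-2^{-25}m)$
which avoids distance one. This contradicts Theorem~\ref{thm:gauge} with
$\rho=1$.

The bound on $m_1(V)$ follows in both cases, and it implies the bound on
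$\chi_m(V)$. \qed

\subsection{Proof of Corollary~\ref{cor:classes}}

We use two classical results on Euclidean sections. In both, $V$ has
dimension $n$ and $c_0>0$ is an absolute constant.

\begin{itemize}
\item (Milman \cite{Mil}; see also \cite{FLM}.) Suppose that
$\|x\|\leq|x|$ on $V$ for a Euclidean norm $|\cdot|$, and let $M$ be the
mean of $\|\cdot\|$ on the Euclidean unit sphere. Then
$k(V)\geq c_0M^2n$.
\item (Figiel, Lindenstrauss and Milman \cite{FLM}.) If $V$ has cotype
$2$ constant $C$, then $k(V)\geq c_0n/C^2$.
\end{itemize}

For (1), let $K$ be the unit ball of $V$, let $D\subseteq K$ be an
ellipsoid realizing the volume ratio, and let $|\cdot|$ be the norm with
unit ball $D$. Then $\|x\|\leq|x|$. Integration in polar coordinates and
Jensen's inequality give
\[
v^n=\frac{\vol K}{\vol D}=\E\,\|\omega\|^{-n}\geq M^{-n},
\]
where $\omega$ is uniform on the Euclidean unit sphere. Hence
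$k(V)\geq c_0n/v^2$, and Theorem~\ref{thm:main} applies.

Statement (2) follows from the second result and
Theorem~\ref{thm:main}. It implies (3), because the cotype $2$ constants
of $L_p$ and $S_p$ are bounded by an absolute constant for
$1\leq p\leq2$. For $L_p$ this is a consequence of Khintchine's
inequality, and for $S_p$ it is a theorem of
Tomczak-Jaegermann~\cite{TJ}. \qed

\subsection{Proof of Corollary~\ref{cor:voronoi}}

Nonzero vectors of $\Lambda$ have norm at least $2$ in $V_\Lambda$. So
the set $\Lambda+\frac12\operatorname{int}\Vor(\Lambda)$ avoids distance
one. Its density is $2^{-n}$, which is the known lower bound.

Let $\lambda$ be the least Euclidean length of a nonzero vector of
$\Lambda$. The cell $\Vor(\Lambda)$ contains the Euclidean ball of radius
$\lambda/2$, which occupies the fraction $\Delta(\Lambda)$ of its volume.
The volume ratio of $V_\Lambda$ is thus at most
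$\Delta(\Lambda)^{-1/n}$, and the upper bound follows from
Corollary~\ref{cor:classes}(1).

Finally, let $\Lambda$ be a Haar random lattice of covolume one. If
$\Delta(\Lambda)<4^{-n}$, then the centered ball of volume $2^{-n}$
contains a nonzero vector of $\Lambda$. By Siegel's mean value
theorem~\cite{Sie}, the expected number of nonzero lattice vectors in a
ball equals the volume of the ball. Therefore
$\Delta(\Lambda)^{2/n}\geq1/16$ with probability at least $1-2^{-n}$.
\qed

\begin{remark}
The proof of Claim~\ref{claim:initial} needs the initial direction
$\omega$ to remain spread out after a change of measure whose relative
entropy is proportional to $m$. For the cube, the analogous direction is
a facet normal, which carries only about $\log m$ bits, and the argument
fails. Thus a further idea is needed to decide whether
$m_1(V)\leq e^{-c\dim V}$ holds for every normed space $V$.
\end{remark}

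\begin{thebibliography}{BBMP19}

\bibitem[ABS25]{ABS}
N.~Alon, M.~Buci\'c and L.~Sauermann,
\emph{Unit and distinct distances in typical norms},
Geom. Funct. Anal. \textbf{35} (2025), 1--42.

\bibitem[BBMP19]{BBMP}
C.~Bachoc, T.~Bellitto, P.~Moustrou and A.~P\^echer,
\emph{On the density of sets avoiding parallelohedron distance~1},
Discrete Comput. Geom. \textbf{62} (2019), 497--524.

\bibitem[BPT15]{BPT}
C.~Bachoc, A.~Passuello and A.~Thiery,
\emph{The density of sets avoiding distance~1 in Euclidean space},
Discrete Comput. Geom. \textbf{53} (2015), 783--808.

\bibitem[BLM13]{BLM}
S.~Boucheron, G.~Lugosi and P.~Massart,
\emph{Concentration inequalities},
Oxford University Press, 2013.

\bibitem[EL18]{EL}
R.~Eldan and J.~R. Lee,
\emph{Regularization under diffusion and anticoncentration of the
information content},
Duke Math. J. \textbf{167} (2018), 969--993.

\bibitem[FLM77]{FLM}
T.~Figiel, J.~Lindenstrauss and V.~D. Milman,
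\emph{The dimension of almost spherical sections of convex bodies},
Acta Math. \textbf{139} (1977), 53--94.

\bibitem[F\"ol85]{Fol}
H.~F\"ollmer,
\emph{An entropy approach to the time reversal of diffusion processes},
in: Stochastic differential systems, Lecture Notes in Control and
Inform. Sci. \textbf{69}, Springer, 1985, 156--163.

\bibitem[FW81]{FW}
P.~Frankl and R.~M. Wilson,
\emph{Intersection theorems with geometric consequences},
Combinatorica \textbf{1} (1981), 357--368.

\bibitem[KS91]{KS}
I.~Karatzas and S.~E. Shreve,
\emph{Brownian motion and stochastic calculus},
second edition, Springer, 1991.

\bibitem[Leh13]{Leh}
J.~Lehec,
\emph{Representation formula for the entropy and functional
inequalities},
Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{49} (2013), 885--899.

\bibitem[Mil71]{Mil}
V.~D. Milman,
\emph{A new proof of A.~Dvoretzky's theorem on cross-sections of convex
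bodies},
Funct. Anal. Appl. \textbf{5} (1971), 288--295.

\bibitem[Rai00]{Rai}
A.~M. Raigorodskii,
\emph{On the chromatic number of a space},
Russian Math. Surveys \textbf{55} (2000), 351--352.

\bibitem[Sie45]{Sie}
C.~L. Siegel,
\emph{A mean value theorem in geometry of numbers},
Ann. of Math. (2) \textbf{46} (1945), 340--347.

\bibitem[TJ74]{TJ}
N.~Tomczak-Jaegermann,
\emph{The moduli of smoothness and convexity and the Rademacher averages
of trace classes $S_p$ $(1\leq p<\infty)$},
Studia Math. \textbf{50} (1974), 163--182.

\end{thebibliography}
\end{document}
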